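# Loop spaces of finite complexes at large primes: the conjectures of Moore and Anick

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a simply connected finite complex. We prove that Moore's exponent conjecture holds for $X$ at all but finitely many primes. We show that for every prime $p>\dim X$ the space $\Sigma^2\Omega X$ is $p$-locally a wedge of spheres and Moore spaces. Anick's conjecture predicts the same for $\Sigma\Omega X$ at almost all primes. We prove this prediction when the loop homology has no $p$-torsion, and disprove it in general with an 8-dimensional complex for which it fails at every odd prime.

## 1. Introduction

Dobrinskaya [Do] split the loop space of a polyhedral product of suspensions stably, in terms of complements of diagonal arrangements. Much later work on loops on polyhedral products, such as [HST, SV, El], tests two conjectures about an arbitrary simply connected finite complex $X$. Call $X$ *elliptic* if $\pi_*(X)\otimes\mathbb Q$ is finite-dimensional, and *hyperbolic* otherwise. Say that $X$ *has an exponent at $p$* if one power of $p$ kills all the $p$-torsion of $\pi_*(X)$.

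**Moore's conjecture.** For each prime $p$, $X$ has an exponent at $p$ if and only if $X$ is elliptic.

**Anick's conjecture** ([An92], as stated in [SV]). For almost all $p$, $\Omega X_{(p)}$ is a finite-type product of spheres, loop spaces of spheres, and the Cohen–Moore–Neisendorfer spaces $S^{2m+1}\{p^r\}$ and $T^{2m+1}\{p^r\}$.

Such a product decomposition exists if and only if $\Sigma\Omega X_{(p)}$ is a wedge of spheres and Moore spaces [An92; SV, §2.2].

### Previous results

McGibbon and Wilkerson [MW] proved that if $X$ is elliptic, then for almost all $p$ the space $\Omega X_{(p)}$ is a finite product of odd spheres and their loop spaces. In particular $X$ has an exponent at these primes.

For hyperbolic $X$, Selick [Se] treated torsion-free suspensions, and Anick [An89b] treated certain two-cones. Stelzer [St] proved that there is no exponent at large $p$ provided $H_*(\Omega X;\mathbb Z)$ has no $p$-torsion. This hypothesis, which is omitted in the summary in [BW], can fail at every prime [An86, Av]. Recent papers establish Moore's conjecture at almost all primes for particular families [Hu, El, BCHST].

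Stanton and Vylegzhanin [SV] proved Anick's conjecture for moment-angle complexes and many other polyhedral products. Their general criterion requires the loop homology to be torsion-free and generated in bounded degrees.

### New results

Throughout, $p$ is an odd prime. In Theorems A–C, $X$ is a simply connected finite complex of dimension $d\ge2$.

**Theorem A.** Let $X$ be hyperbolic and $r$-connected. If $d\le 2p-3$, or if $d\le r(p-1)$, then $X$ has no exponent at $p$. Hence, by [MW], every simply connected finite complex satisfies Moore's conjecture at all but finitely many primes.

**Theorem B.**

(a) If $d\le 2p-3$, then $\Sigma^\infty\Omega X_{(p)}$ is a wedge of spheres and Moore spectra.

(b) If $d<p$, then $\Sigma^2\Omega X_{(p)}$ is a wedge of spheres and Moore spaces.

In particular all reduced powers $P^i$, $i>0$, vanish on $H^*(\Omega X;\mathbb F_p)$ when $d\le2p-3$. Anick [An89a] had proved that $p$-th powers vanish for large $p$. The complex $S^3\cup_{\alpha_1}e^{2p+1}$ shows that the bound in (a) is sharp up to an additive constant.

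**Theorem C.** If $d<p$ and $H_*(\Omega X;\mathbb Z)$ has no $p$-torsion, then $\Sigma\Omega X_{(p)}$ is a wedge of spheres, and $\Omega X_{(p)}$ is a product of spheres and loop spaces of spheres.

**Theorem D.** There is a simply connected finite complex $Z$ of dimension $8$ such that, for every odd prime $p$, $\Sigma\Omega Z_{(p)}$ is not a wedge of spheres and Moore spaces. Thus Anick's conjecture is false, and two suspensions are needed in Theorem B(b).

Theorem A also uses a quantitative Cartan–Serre theorem, which needs no finiteness hypothesis.

**Theorem E.** For each $n\geq2$ there is an integer
$$\kappa(n)\le \frac{n}{2p-2}+\lceil\log_2n\rceil\,(2\log_pn+3)$$
with the following property. If $X$ is any simply connected space and $z\in H_n(\Omega X;\mathbb Z_{(p)})$ is rationally primitive, then $p^{\kappa(n)}z$ is spherical modulo torsion.

The leading term is optimal, by Bott's divisibility theorem for $\Omega SU$. For related bounds for infinite loop spaces, see [Be, Ma].

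We do not settle Moore's conjecture at the finitely many remaining primes.

## 2. Conventions and quoted facts

Put $k=\mathbb Z_{(p)}$. Homology has coefficients in $k$ unless stated otherwise. In §§3–6, spheres are $p$-local. We work in the $\infty$-categories of spaces, spectra and complexes $D(k)$. A *local system* on $X$ is a functor out of the $\infty$-groupoid $X$.

An object is *$c$-connective* if its homotopy groups vanish in degrees below $c$. A map is *$c$-connected* if its fibres are $(c-1)$-connected. Over a complex of dimension at most $c$, maps and sections lift along $c$-connected maps.

For a pointed space or spectrum $Y$, write $CY=Hk\wedge Y\in D(k)$ and $RY=\Omega^\infty CY$. We use three known facts.

**(F1)** The fibre $\bar S$ of $S_{(p)}\to Hk$ is $(2p-3)$-connective. The identity of $\tau_{\le\ell}\bar S$ is killed by $p^{c(\ell)}$, for an integer $c(\ell)\le \ell/(2p-2)+3$ [Ma, Theorem 2.8].

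**(F2)** For each $j\geq1$ there is an element of finite order in $\pi_*(S^{2j+1})$ whose stabilization has order $p^j$ [Gr].

**(F3)** The Goodwillie tower of the identity [Go, AM] has $P_1Y=\Omega^\infty\Sigma^\infty Y$ and natural fibre sequences
$$P_wY\to P_{w-1}Y\to\Omega^\infty\Sigma\,\mathbb D_wY,\qquad \mathbb D_wY=(\partial_w\wedge Y^{\wedge w})_{h\Sigma_w}.$$
If $Y$ is $c$-connected with $c\geq1$, then $Y\to P_wY$ is $((w+1)c+1)$-connected.

Fix a positive integer $q$ that is a primitive root modulo $p$. On a $p$-local suspension $Y$, let $\psi$ be the self-equivalence of degree $q$ in the suspension coordinate. For $w<p$, the spectrum $\mathbb D_wY$ is a natural retract of $\partial_w\wedge Y^{\wedge w}$. Therefore
$$\psi\text{ acts on }\pi_*\mathbb D_wY\text{ as multiplication by }q^w\qquad(w<p).\tag{1}$$
For a fibrewise suspension, the same holds on the homotopy groups of the spectrum of sections. Note that $q^w-q^j$ is a unit of $k$ for $1\le j<w<p$.

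## 3. Realizing local systems: proof of Theorem B

The chains of $\Omega X$ form a local system on $X$, which we realize with fibre a wedge of Moore spaces. We allow only self-maps of this wedge that preserve its *decreasing* filtration by dimension. These self-maps involve only small stems, so all obstructions vanish over a base of small dimension.

**Proposition 3.1.** Let $X$ be simply connected of dimension $d\geq2$, with base point $x_0$. Let $\mathcal M:X\to D(k)$ be a local system, and put $H_i=H_i(\mathcal M(x_0))$.

(a) Suppose that $d\le2p-3$ and that $H_i=0$ for $i<0$. Then $\mathcal M\simeq C\mathcal W$ for a local system $\mathcal W$ of spectra whose fibre is the wedge of Moore spectra $\bigvee_iM(H_i,i)$.

(b) Suppose that $d<p$, that $H_i=0$ for $i<2$, and that $H_2$ is free. Then $\mathcal M\simeq C\mathcal W$ for a local system $\mathcal W$ of pointed spaces whose fibre is the wedge of Moore spaces $\bigvee_iM(H_i,i)$.

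*Proof.* Let $i$ range over the integers $\geq0$ in (a), and over the integers $\geq2$ in (b). Put $W_i=M(H_i,i)$ and $W^i=\bigvee_{j\ge i}W_j$. Consider the filtered object
$$W^\bullet=(\cdots\to W^{i+1}\to W^i\to\cdots).$$
It is the coproduct of the filtered objects freely generated by $W_i$ in position $i$. The same is true after applying $C$. So the spaces of filtered endomorphisms are
$$E=\operatorname{End}(W^\bullet)=\prod_i\operatorname{Map}(W_i,W^i),\qquad E'=\operatorname{End}(CW^\bullet)=\prod_i\operatorname{Map}(CW_i,CW^i).$$

Since $k$ is a principal ideal domain, $\mathcal M(x_0)\simeq\bigoplus_iH_i[i]$. Truncation is functorial, so the Whitehead tower $\tau_{\ge\bullet}\mathcal M$ is a local system of filtered complexes with fibre $CW^\bullet$. It suffices to lift its classifying map along
$$B\operatorname{Aut}(W^\bullet)\to B\operatorname{Aut}(CW^\bullet)\tag{2}$$
and then forget the filtration.

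(a) The map $E\to E'$ comes from a map of spectra with fibre $\prod_i\operatorname{map}(W_i,\bar S\wedge W^i)$. Here $W_i$ has cells in dimensions $i$ and $i+1$, while $\bar S\wedge W^i$ is $(i+2p-3)$-connective. So $E\to E'$ is $(2p-4)$-connected, and in particular bijective on $\pi_0$. Hence (2) is $(2p-3)$-connected and the lift exists.

(b) Whitehead products now contribute to the fibre of $E\to E'$. We remove them by requiring compatibility with $\psi$.

Each $W_i$ is the localization of a double suspension. The maps $\psi$ on the $W_i$ give an automorphism of $W^\bullet$ with $C\psi\simeq q$. The map $E\to E'=\prod_i\operatorname{Map}_*(W_i,RW^i)$ is a double loop map. Its fibre is $\prod_i\operatorname{Map}_*(W_i,\Phi^i)$, where $\Phi^i$ is the fibre of $W^i\to RW^i$.

Put $f(t)=\prod_{w=2}^{p-1}(t-q^w)$, so that $f(q)$ is a unit of $k$. Factor the Hurewicz map as
$$W^i\to P_{p-1}W^i\to\cdots\to P_1W^i\to RW^i.$$
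By (F1), (F3) and (1), $f(\psi)$ annihilates $\pi_a\Phi^i$ whenever
$$a\le\min\{p(i-1),\ i+2p-4\}.$$
Since $d\le p-1$, this range includes $a\le i+d$ when $i\ge3$, and $a\le d+1$ when $i=2$. Recall that $W_2$ is a wedge of spheres. It follows that $f(\psi)^2$ annihilates $[\Sigma^jW_i,\Phi^i]$ for all $i$ and all $0\le j\le d-1$.

Let $\psi_*$ denote postcomposition, and put $T=\psi_*-q$ on $\pi_*E$ and $\pi_*E'$. We have shown that $T$ is invertible on the kernel of $\pi_jE\to\pi_jE'$ for $j\le d-1$, and on its cokernel for $1\le j\le d$. Therefore this map induces isomorphisms on $\ker T$ and $\operatorname{coker}T$ for $1\le j\le d-1$. For $j=d$ it induces a surjection on $\operatorname{coker}T$.

Now work in the $\infty$-category of filtered objects equipped with an automorphism. The endomorphism space $E^\psi$ of $(W^\bullet,\psi)$ is the homotopy equalizer of postcomposition and precomposition with $\psi$ on $E$. Postcomposition is a loop map. Precomposition is the $q$-th power map of the double loop space $E$. Identify the homotopy groups of all components of $E$ by translation. For $j\geq1$ we obtain exact sequences
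$$0\to\operatorname{coker}(T|\pi_{j+1}E)\to\pi_j(E^\psi,\mathrm{id})\to\ker(T|\pi_jE)\to0,$$
and compatible sequences for $E'$. So $\pi_j(E^\psi,\mathrm{id})\to\pi_j(E'^{\,C\psi},\mathrm{id})$ is bijective for $1\le j\le d-2$ and surjective for $j=d-1$. Equivalently,
$$B\operatorname{Aut}(W^\bullet,\psi)\to B\operatorname{Aut}(CW^\bullet,C\psi)$$
is $d$-connected on universal covers.

Multiplication by $q$ is an automorphism of the local system $\tau_{\ge\bullet}\mathcal M$. The pair $(\tau_{\ge\bullet}\mathcal M,q)$ is classified by a map $X\to B\operatorname{Aut}(CW^\bullet,C\psi)$. This map lifts, because $X$ is simply connected and $d$-dimensional. Forgetting the automorphism gives the required lift along (2). ∎

Let $\Pi(x)$ be the space of paths from $x_0$ to $x$. The local system $\Pi$ is freely generated by one point at $x_0$, and $\Pi(x_0)=\Omega X$.

*Proof of Theorem B.* For (b), put $\mathcal F=S^2\wedge\Pi_+$. Proposition 3.1(b) gives an equivalence $\theta:C\mathcal F\simeq C\mathcal W$.

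By freeness, homotopy classes of maps $\mathcal F\to\mathcal W$ are the elements of $\pi_2\mathcal W(x_0)$. Likewise, homotopy classes of maps $C\mathcal F\to C\mathcal W$ are the elements of $H_2\mathcal W(x_0)$. By the Hurewicz theorem, $\theta$ is induced by a map $\mathcal F\to\mathcal W$. At $x_0$ this is a homology isomorphism
$$S^2\vee\Sigma^2\Omega X_{(p)}\simeq S^2\wedge(\Omega X)_+\longrightarrow\bigvee_{i\geq2}W_i .$$
Hence $\Sigma^2\Omega X_{(p)}\simeq\bigvee_{i\ge3}W_i$.

For (a), use $\mathcal F=\Sigma^\infty_+\Pi$ and Proposition 3.1(a) in the same way. ∎

Here is a consequence for the arrangements of [Do]. Let $K$ be a simplicial complex on $m$ vertices. Let $D_K\subset\mathbb R^m$ be the complement of the subspaces $x_{j_1}=\dots=x_{j_s}$, for $\{j_1,\dots,j_s\}\notin K$.

**Corollary 3.2.** If $p\ge\dim K+3$, then $\Sigma^\infty_+D_K$ is $p$-locally a wedge of spheres and Moore spectra, whatever the number of vertices.

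*Proof.* By Dobrinskaya's splitting [Do, §6], a suspension of $\Sigma^\infty_+D_K$ is a retract of $\Sigma^\infty\Omega(S^2)^K$. The polyhedral product $(S^2)^K$ has dimension $2\dim K+2$, so Theorem B(a) applies. A bounded-below spectrum is a wedge of Moore spectra exactly when its Hurewicz homomorphisms are split surjective. This property passes to retracts. ∎

## 4. The torsion-free case: proof of Theorem C

Put $G=\Omega X$. Let $\mathcal S$ be the fibrewise unreduced suspension of $\Pi$, pointed by the south pole, so that $\mathcal S(x_0)\simeq\Sigma G$. By Proposition 3.1(b), $C\mathcal S\simeq C\mathcal W$. The fibre $W=\bigvee_\lambda S^{n_\lambda}$ of $\mathcal W$ is a finite-type wedge of simply connected spheres. The Hurewicz map
$$\mathcal S\to R\mathcal S\simeq R\mathcal W$$
sends the north poles to a section $s$ of $R\mathcal W$.

**Step 1: $s$ lifts to $\Omega\Sigma\mathcal W$.** Put $\mathcal Y=\Sigma\mathcal W$, with $\psi$ acting on the new suspension coordinate. Write $\Gamma$ for sections over $X$, and put $N_w=\pi_0\Gamma(\Omega P_w\mathcal Y)$.

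The map $\Omega P_1\mathcal Y\to R\mathcal W$ is fibrewise $(2p-1)$-connected, so $s$ lifts to $N_1$. By (F3) there are $\psi$-equivariant exact sequences of groups
$$\pi_1\Gamma\mathbb D_w\mathcal Y\to N_w\to N_{w-1}\xrightarrow{\ o\ }\pi_0\Gamma\mathbb D_w\mathcal Y .$$

Let $2\le w<p$. By (1) and induction, $N_{w-1}$ has a finite $\psi$-invariant normal series such that $\psi$ acts on each factor as the $q^j$-th power, for some $1\le j<w$. Suppose that $o$ vanishes on one term of this series and that $g$ lies in the next. Then
$$q^wo(g)=o(\psi g)=q^jo(g),$$
so $o(g)=0$. Thus $o=0$, and $s$ lifts to $N_{p-1}$.

Finally, $\Omega\mathcal Y\to\Omega P_{p-1}\mathcal Y$ is fibrewise $2p$-connected. So $s$ lifts to $\Omega\mathcal Y$.

**Step 2: compression.** Identify $\Omega\Sigma\mathcal W$ with the fibrewise James construction $J\mathcal W$. Put $m=\lfloor d/2\rfloor$, so that $m+1<p$. The inclusion $J_mW\to JW$ is $(2m+1)$-connected, so $s$ lifts to $J_m\mathcal W$.

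The system $\mathcal S$ is the pushout of $*\leftarrow\Pi\to*$. Hence a pointed map out of $\mathcal S$ consists of a section and a path from its value at $x_0$ to the base point. Since $J_mW$ and $RW$ are simply connected, the map $\mathcal S\to R\mathcal W$ lifts to $J_m\mathcal W$.

Evaluate at $x_0$ and project $W$ to its summands. We obtain maps
$$g_\lambda:\Sigma G\to J_mS^{n_\lambda}$$
that pull the bottom cohomology generators back to a basis $\{x_\lambda\}$ of $\widetilde H^*(\Sigma G)$.

**Step 3: maps to spheres.** For each $n\geq2$ there is a map $\Omega J_mS^n\to\Omega S^n$ of degree one on the bottom cell. For odd $n$, this holds because $S^n$ is a retract of $JS^n$. For even $n$, since $m+1<p$, there is the standard equivalence
$$S^{n-1}\times\Omega S^{n(m+1)-1}\simeq\Omega J_mS^n,$$
given by the bottom cell and the attaching map of the top cell of $J_{m+1}S^n$ (cf. [To]). Project to $S^{n-1}$ and include it in $\Omega S^n$.

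Composing these maps with the adjoints of the $g_\lambda$ gives maps $G\to\Omega S^{n_\lambda}$ whose adjoints still detect the $x_\lambda$. By finite type, $\prod_\lambda\Omega S^{n_\lambda}$ is equivalent to the weak product. The weak product maps to $\Omega W$ by loop multiplication. The adjoint $\Sigma G\to W$ of the resulting map $G\to\Omega W$ is a cohomology isomorphism, so $\Sigma G_{(p)}\simeq W$.

Thus $G_{(p)}$ is a retract of $\Omega W$. By the Hilton–Milnor theorem, $\Omega W$ is a finite-type product of spheres and loop spaces of spheres. This class is closed under retracts [SV, §2.2]. ∎

## 5. Spherical classes: proof of Theorem E

Fix $n\geq2$. Put $N=p^{\lfloor\log_pn\rfloor}$ and
$$\lambda(t)=N\sum_{i=1}^n\frac{(-1)^{i-1}}{i}(t-1)^i=\sum_ac_at^a\in k[t].$$
For a connected loop space $G$, let $[a]$ be the $a$-th power map. Define
$$e=\sum_ac_a[a]_*:H_n(G)\to H_n(G).$$
This is the first Eulerian idempotent with its denominators cleared. It commutes with loop maps. On rational primitives, $[a]_*$ acts as $a$, so $e$ acts as $\lambda'(1)=N$. If $G$ is a simplicial monoid, $e$ is induced by the linear self-map $g\mapsto\lambda(g)$ of $k[G]$.

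**Lemma 5.1.** If $E$ is a 1-connective $Hk$-module with $\pi_nE=0$, then $e=0$ on $H_n(\Omega^\infty E)$.

*Proof.* By the Dold–Thom theorem, $\Omega^\infty E$ is equivalent as an $H$-space to the free commutative monoid $SP^\infty Y$ on a connected pointed simplicial set $Y$ with $H_n(Y)=0$. We have $k[SP^\infty Y]=\operatorname{Sym}V$, where $V$ is spanned by the elements $y-1$. Note that $\pi_*V=\widetilde H_*(Y)$.

The module $\operatorname{Sym}^aV$ is $a$-connective [DP]. So $\operatorname{Sym}V\to\operatorname{Sym}V/\operatorname{Sym}^{>n}V$ is an isomorphism on $\pi_n$. In this torsion-free quotient $\lambda=N\log$, so
$$\lambda(y_1\cdots y_s)=\sum_i\lambda(y_i).$$
Thus $e$, followed by the quotient map, factors through $V$. Since $\pi_nV=0$, the lemma follows. ∎

**Lemma 5.2.** Let $X'\to X\to X''$ be a fibre sequence of simply connected spaces. If $z\in H_n(\Omega X)$ maps to zero in $H_n(\Omega X'')$, then $ez$ lies in the image of $H_n(\Omega X')$.

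*Proof.* Model $X\to X''$ by a surjection of reduced simplicial sets, and take Kan loop groups. This gives an exact sequence
$$1\to K\to G\to B\to1$$
of connected, degreewise free simplicial groups, which models the looped fibre sequence. In each simplicial degree, after a change of basis, $G=B*F$ with $F$ free and mapping trivially to $B$.

Write $I_\Gamma$ for the augmentation ideal of $k[\Gamma]$. If $\Gamma$ is free, then $I_\Gamma$ is a free $k[\Gamma]$-module. Moreover $k[\Gamma]/I_\Gamma^s$ is the truncated tensor algebra on the elements $x-1$, for $x$ in a basis of $\Gamma$. Put
$$\Phi^s=k[K]\cap I_G^s.$$

*Claim 1: the inclusion $k[K]/\Phi^s\to k[G]/I_G^s$ has torsion-free cokernel.*

Work in one simplicial degree. The group $K$ is free on the elements $bfb^{-1}$, where $b\in B$ and $f$ runs through a basis of $F$. Let $M$ be the span of the elements $bfb^{-1}-1$. It is a free $k[B]$-module under conjugation. Put $M^a=I_B^{a-1}\cdot M$ for $a\ge1$, and
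$$\Psi^s=I_K^s+\sum_{a_1+\dots+a_t\ge s}M^{a_1}\cdots M^{a_t}.$$
The identity $bxb^{-1}-x=[b-1,x]\,b^{-1}$ shows that $\Psi^s\subset I_G^s$.

Let $V=I_B/I_B^2$ and $U=I_F/I_F^2$. On associated graded algebras, the inclusion $k[K]\subset k[G]$ becomes the map of tensor algebras
$$T(T(V)\otimes U)\to T(V\oplus U),\qquad v_1\cdots v_a\otimes u\mapsto[v_1,[\dots,[v_a,u]]].$$
This map is split injective (Lazard elimination). Indeed, the bracket equals $v_1\cdots v_au$ plus words in which $u$ stands further to the left. So in positive degrees, projecting to the words that end in a letter of $U$ gives a unitriangular map. Hence $\Psi^s=\Phi^s$, and Claim 1 follows.

*Claim 2: $I_G^s$ and $\Phi^s$ are $s$-connective.*

Over a simplicial ring, the tensor product of an $a$-connective module and a degreewise free $b$-connective module is $(a+b)$-connective [Qu, II.6]. For $\Gamma=K,G,B$, the ideal $I_\Gamma$ is 1-connective and degreewise free. So $I_\Gamma^s=I_\Gamma^{s-1}\otimes_{k[\Gamma]}I_\Gamma$ is $s$-connective.

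The simplicial $k[B]$-module $L=I_K/I_K^2$ is 1-connective, and in each degree it is isomorphic to the free module $M$. Hence $L^a=I_B^{a-1}L$ is $a$-connective. The quotients $L^a/L^{a+1}$ are $a$-connective and degreewise $k$-free. Put
$$Q_t^s=\sum_{a_1+\dots+a_t\ge s}L^{a_1}\otimes\dots\otimes L^{a_t}\subset L^{\otimes t}.$$
We have $Q_1^s=L^s$. For $t\geq2$, the module $Q_t^s$ has a finite filtration with quotients
$$L^s\otimes L^{\otimes(t-1)}\qquad\text{and}\qquad(L^a/L^{a+1})\otimes Q_{t-1}^{s-a}\quad(1\le a<s).$$
By induction on $t$, it is $s$-connective.

Now filter $\Phi^s$ by the simplicial submodules $\Phi^s\cap I_K^t$, for $1\le t\le s$. Since $\Phi^s=\Psi^s$, the last term is $I_K^s$ and the successive quotients are the $Q^s_t$ with $t<s$. This proves Claim 2.

*Conclusion.* Put $A=k[G]/I_G^{n+1}$ and $A_K=k[K]/\Phi^{n+1}\subset A$. By Claim 2,
$$\pi_nA=H_n(G),\qquad \pi_nA_K=H_n(K).$$
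The class $z$ comes from $\pi_nJ$, where $J=\ker(k[G]\to k[B])$. So it suffices to show that $e$ maps $J$ into $A_K$.

The module $J$ is spanned by the elements $gx-g$, with $g\in G$ and $x\in K$. In $A\otimes\mathbb Q$,
$$e(gx-g)=N(\log(gx)-\log g).$$
The subalgebra $A_K\otimes\mathbb Q$ contains $\log x$. It is stable under $\operatorname{Ad}g$, hence under $\operatorname{ad}(\log g)=\log\operatorname{Ad}g$. By the Baker–Campbell–Hausdorff formula, it contains $e(gx-g)$. By Claim 1, $e(gx-g)$ lies in $A_K$. ∎

*Proof of Theorem E.* Localize $X$ at $p$. Let $X_j$ be its $j$-connected cover, and put $G_j=\Omega X_j$. For $1\le j<n$, put $j'=\min(2j,n)$ and $\ell=j'-j$. Consider the fibre sequence
$$X_{j'}\to X_j\to\tau_{\le j'}X_j.$$
By the Freudenthal theorem, the base is $\Omega^\infty\Sigma E$ for a spectrum $E$ with homotopy in degrees $[j,j'-1]$.

For connectivity reasons, $\bar S\wedge E\to E$ factors through $\tau_{\le\ell}\bar S\wedge E$. By (F1) it is killed by $p^{c(\ell)}$. Hence $p^{c(\ell)}:E\to E$ factors through $Hk\wedge E$, and therefore through $\tau_{<j'}(Hk\wedge E)$.

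By Lemma 5.1, $e\,[p^{c(\ell)}]_*=0$ on $H_n(\Omega^\infty E)$. By Lemma 5.2,
$$e^2\,[p^{c(\ell)}]_*\,H_n(G_j)\subset\operatorname{im}\big(H_n(G_{j'})\to H_n(G_j)\big).$$

Start at $j=1$ and iterate. After $\lceil\log_2n\rceil$ steps we reach the $(n-1)$-connected space $G_n$, all of whose homology classes in degree $n$ are spherical. The operators commute with the maps $G_{j'}\to G_j$, so their product sends $z$ to a spherical class.

Modulo torsion, this class is $p^{\kappa(n)}z$, where $p^{\kappa(n)}$ is the product of the numbers $N^2p^{c(\ell)}$ over all steps. The lengths $\ell$ sum to $n-1$, which gives the stated bound. ∎

## 6. Proof of Theorem A

As in earlier work on the conjecture (cf. [Se, St]), the torsion comes from Gray's elements (F2).

Since $X$ is hyperbolic, $H_n(\Omega X;\mathbb Q)$ contains a nonzero primitive for infinitely many $n$. For such an $n\geq3$, rescale this primitive to obtain a class $z\in H_n(\Omega X)$ that is not divisible by $p$ modulo torsion. Choose $x\in H^n(\Omega X)$ with $\langle x,z\rangle=1$. Theorem E gives a map $\alpha:S^n\to\Omega X_{(p)}$ with
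$$\langle x,\alpha_*[S^n]\rangle=p^{\kappa(n)}.$$

Next we find a stable map $f:\Sigma^\infty\Omega X_{(p)}\to S^n$ that pulls the generator back to $p^{b(n)}x$, with control on $b(n)$.

*Case $d\le2p-3$.* By Theorem B(a) we can take $b(n)=0$.

*Case $d\le r(p-1)$.* Use the Goodwillie tower $\{T_j\}$ of $\Sigma^\infty\Omega X$ [Ar]. Its $j$-th layer is $(\Sigma^{-1}\Sigma^\infty X)^{\wedge j}$, and $\Sigma^\infty\Omega X\to T_j$ has $r(j+1)$-connective fibre.

Take $j=\lceil n/r\rceil+2$. Then $x$ comes from $T_j$, which has cells of dimension at most $D=j(d-1)$. The obstruction to lifting $x:T_j\to\Sigma^nHk$ to $S^n$ lies in $[T_j,\Sigma^{n+1}\bar S]$. This group embeds in $[T_j,\Sigma^{n+1}\tau_{\le D-n}\bar S]$. By (F1) we can take $b(n)=c(D-n)$.

In the two cases we have $\kappa(n)+b(n)\le\epsilon n+O(\log^2n)$, where respectively
$$\epsilon=\frac1{2p-2},\qquad\epsilon=\frac{d-1}{r(2p-2)}.$$
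In both cases $\epsilon<\tfrac12$.

By (F2), suspending once if $n$ is even, there is an element $\gamma\in\pi_t(S^n)$ of finite order whose stabilization has order $p^{\lfloor(n-1)/2\rfloor}$. Then $\alpha\circ\gamma\in\pi_t(\Omega X_{(p)})$ has finite order. Stabilization followed by $f$ sends it to $p^{\kappa(n)+b(n)}\gamma$. So its order is at least $p$ to the power
$$\lfloor(n-1)/2\rfloor-\kappa(n)-b(n)\ \ge\ (\tfrac12-\epsilon)\,n-O(\log^2n).$$
This tends to infinity with $n$, so $X$ has no exponent at $p$. ∎

## 7. The counterexample: proof of Theorem D

### An obstruction

Write $(E^r,\beta^r)$ for the mod $p$ homology Bockstein spectral sequence. The following obstruction is suggested by the homology of Anick's spaces [AG]; compare the criterion in [An92].

**Lemma 7.1.** Let $F$ be simply connected of finite type, and let $y:F\to K(\mathbb Z/p^r,2n)$ be a map, with $n\ge2$. Suppose that $u\in E^r_{2n-1}(\Omega F)$ and $v\in E^r_{2n}(\Omega F)$ satisfy
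$$\beta^rv=u,\qquad uv=vu,\qquad u^2=0,\qquad(\Omega y)_*u\ne0.$$
If $A$ is a wedge of connected spheres and $p$-primary Moore spaces, then no map $\Sigma A\to F_{(p)}$ has a $p$-local right homotopy inverse after looping.

*Proof.* Put $K=K(\mathbb Z/p^r,2n-1)$, and let $u',v'\in E^r(K)$ be the images of $u,v$. They are nonzero and primitive. They span the reduced part of $E^r(K)$ in degrees at most $2n$. Let $D$ be the differential subalgebra they generate; it is graded commutative.

The element $u'v'^{\,p-1}$ is nonzero, since its iterated coproduct contains $(p-1)!\,u'\otimes v'^{\otimes(p-1)}$. It is not a boundary *in $D$*, because $D_{2np}$ is spanned by the cycle $v'^{\,p}$.

Suppose that $\Omega\Sigma A_{(p)}\to\Omega F_{(p)}$ has a right homotopy inverse $s$. Let $\varphi:\Omega\Sigma A\to K$ be the composite loop map. By the Bott–Samelson and Künneth theorems, $E^r(\Omega\Sigma A)=T(\widetilde E^rA)$. The homology of this algebra is generated by cycles in $\widetilde E^rA$.

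Each summand of $A$ either has dimension at most $2n$ or maps null-homotopically to $K$. Therefore $\varphi_*$ sends $\widetilde E^rA$ into the span of $u'$ and $v'$. It sends the cycles in $\widetilde E^rA$ to multiples of the boundary $u'$. It follows that $\varphi_*$ takes values in $D$, and that it sends every cycle of positive degree to a boundary in $D$.

But $uv^{p-1}$ is a cycle, and $\varphi_*s_*(uv^{p-1})=u'v'^{\,p-1}$. This is a contradiction. ∎

### The complex

We need such a commuting pair $u,v$ at every odd prime, using only finitely many cells. We adapt the idea of Löfwall and Roos [LR] of placing a large abelian subalgebra inside a finitely presented Lie algebra.

Anick [An86] constructed a simply connected finite 4-dimensional complex $Y_0$ whose loop homology has torsion of all orders. Put $Y=Y_0\vee S^2$ and $G=\Omega Y$. Then $\Omega Y_0\times\Omega S^2$ is a retract of $G$. So for every $p$, $H_*(G)$ has $p$-torsion in some odd degree.

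Let $Y_1,Y_2$ be copies of $Y$, and let $S_a,S_b$ be copies of $S^2$. Put
$$B=(Y_1\vee S_a)\times(Y_2\vee S_b),$$
$$Z_0=(Y_1\times Y_2)\cup(S_a\times Y_2)\cup(Y_1\times S_b)\subset B.$$
Then $B=Z_0\cup_wD^4$, where $w:S^3\to Z_0$ is the Whitehead product of $S_a$ and $S_b$.

Let $V=Y\vee S_a\vee S_b$. Map $V$ to $Z_0$ by the diagonal $Y\to Y_1\times Y_2$ and the inclusions of the two spheres. Together with $w$, this gives a map $V\vee S^3\to Z_0$. Define
$$Z=Z_0\cup_{V\vee S^3}(V\times S^3).$$
After cellular approximation, $Z$ is a simply connected finite complex of dimension $8$.

Since $V\times D^4$ deformation retracts to $V\vee D^4$, we have
$$Z\cup_{V\times S^3}(V\times D^4)\simeq Z_0\cup_wD^4=B.\tag{3}$$
Let $F$ be the homotopy fibre of the resulting map $Z\to B$. Both factors of $B$ lie in $Z$, so $\Omega Z\to\Omega B$ has a right homotopy inverse. Hence $\Omega Z\simeq\Omega F\times\Omega B$, and $\Omega F\to\Omega Z$ has a left homotopy inverse.

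The group $\Omega Z$ acts on the pointed space $F$. On $\Omega F$ this action is conjugation. After forgetting the base point of $F$, it is the holonomy action through $\Omega B$.

Let $i_1,i_2:G\to\Omega Z$ be the loop maps induced by $Y_1$ and $Y_2$. Let $\tilde w:S^3\to F$ be the lift of $w$ given by the disc $D^4$. Define
$$\rho:G_+\wedge S^3\to F,\qquad\rho(g,t)=i_1(g)\cdot\tilde w(t),$$
and let $\hat\rho:G_+\wedge S^2\to\Omega F$ be its adjoint.

**Lemma 7.2.** The map $\rho$ is split injective on homology.

*Proof.* Let $\widetilde V$ be the homotopy fibre of $V\to B$. Pulling the universal $\Omega B$-bundle back over (3) shows that
$$F\cup_{\widetilde V\times S^3}(\widetilde V\times D^4)$$
is contractible. By excision, $z\mapsto z\times[S^3]$ induces an isomorphism $H_j(\widetilde V)\cong\widetilde H_{j+3}(F)$.

Under this isomorphism, $\rho_*$ is induced by the orbit map $G\xrightarrow{i_1}\Omega B\to\widetilde V$. Collapsing $S_a$ and $S_b$ maps $\widetilde V$ to the homotopy fibre $(G\times G)/\Delta G$ of the diagonal $Y\to Y\times Y$. The composite $G\to(G\times G)/\Delta G$ is an equivalence. So the orbit map has a left homotopy inverse. ∎

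**Lemma 7.3.** Any two elements in the image of $\hat\rho_*$ on reduced mod $p$ homology commute in the graded sense.

*Proof.* We may compute in the cocommutative Hopf algebra $H=H_*(\Omega Z;\mathbb F_p)$, which contains $H_*(\Omega F;\mathbb F_p)$. Write $z\cdot x=\sum\pm z'x\,\chi(z'')$ for the adjoint action, where $\chi$ is the antipode.

Put $A=H_*(G;\mathbb F_p)$. Let $a,b\in H_1$ and $w=\pm[a,b]\in H_2$ be the classes given by $S_a$, $S_b$ and $w$. The image in question is $M=i_1(A)\cdot w$.

The products used to build $Z$ give the following relations:

- $i_1(A)$ commutes with $i_2(A)$;
- $a$ commutes with $i_2(A)$, and $b$ commutes with $i_1(A)$;
- $w$ commutes with $a$, with $b$, and with the image of the diagonal $\Delta A\subset A\otimes A$.

Thus $A\otimes A$ acts on $H$, and $\Delta A$ acts on $w$ through the counit. The shear isomorphisms give $(A\otimes1)\Delta A=A\otimes A=(1\otimes A)\Delta A$. Therefore
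$$M=i_1(A)\cdot w=(A\otimes A)\cdot w=i_2(A)\cdot w .$$
The last description shows that $a$ commutes with $M$. The first shows that $b$ does. Hence $w=\pm[a,b]$ commutes with $M$.

Finally, $M$ is stable under $i_1(A)$. So for $z\in i_1(A)$ and $m\in M$,
$$[z\cdot w,m]=\sum\pm z'\cdot[w,\chi(z'')\cdot m]=0.\qquad∎$$

*Proof of Theorem D.* Fix an odd prime $p$. Choose a summand $\mathbb Z/p^r$ of $H_{2n-3}(G)$, for some $r\geq1$ and $n\ge2$. By Lemma 7.2 there is a map $y:F\to K(\mathbb Z/p^r,2n)$ such that $y\rho$ carries the triple suspension of this summand isomorphically onto $H_{2n}(K(\mathbb Z/p^r,2n))$.

The summand gives mod $p$ classes $\bar u,\bar v$ with $\beta^r\bar v=\bar u$. Put
$$u=\hat\rho_*(\bar u\times[S^2]),\qquad v=\hat\rho_*(\bar v\times[S^2]).$$
Then $\beta^rv=u$, and $(\Omega y)_*u\neq0$ in $E^r$. By Lemma 7.3, $uv=vu$ and $2u^2=0$. So Lemma 7.1 applies to $F$.

On the other hand, the retraction $\Omega Z\to\Omega F$ has an adjoint $\Sigma\Omega Z\to F$. The loop map of this adjoint has a right homotopy inverse, namely
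$$\Omega F\to\Omega Z\to\Omega\Sigma\Omega Z.$$
By Lemma 7.1, the simply connected space $\Sigma\Omega Z_{(p)}$ is not a wedge of spheres and Moore spaces. ∎
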